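\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\LL}{\mathbf L}
\newcommand{\T}{\mathbf T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}

\title{Mirror Symmetry for Degenerating Calabi--Yau Complete Intersections in Toric Varieties and the Monodromy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

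\begin{document}
\maketitle

\begin{abstract}
We extend the mirror duality for Hodge numbers of Calabi--Yau complete intersections in toric varieties to all regular one-parameter degenerations. The mirror of such a degeneration is a function on a toric orbifold with a $\C^*$-action. Its twisted sectors give the Hodge numbers of every eigenspace of the monodromy. Its fixed critical points account for all poles of the motivic zeta function. It follows that these degenerations have the Monodromy Property of Halle and Nicaise in every dimension.

The same duality proves the local motivic monodromy conjecture for all Newton non-degenerate hypersurface singularities.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $X$ and $X^*$ be maximal projective crepant partial desingularizations of the Calabi--Yau hypersurfaces attached to two dual reflexive polyhedra of dimension $n\ge4$. Batyrev \cite{Ba} proved that $h^{n-2,1}(X)=h^{1,1}(X^*)$. Batyrev and Borisov \cite{BB2} extended this to $d$-dimensional complete intersections and to all stringy Hodge numbers:
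\begin{equation}\label{BB}
h^{p,q}_{\rm st}(X)=h^{p,d-q}_{\rm st}(X^*).
\end{equation}
A shorter proof is in \cite{BM}. Versions for toric Landau--Ginzburg models are in \cite{GKR,HL,Wa}.

Suppose now that the coefficients of the equations of $X$ are rational functions of a parameter $t$, and let $t$ tend to $0$. Two finer invariants appear. First, each Hodge number splits into parts $h^{p,q}_\alpha(X)$, $\alpha\in\Q/\Z$, according to the eigenvalue $e^{2\pi i\alpha}$ of the monodromy. Second, the class of $X$ is replaced by the motivic zeta function of Halle and Nicaise \cite{HN},
\[
Z_X(T)=\sum_{k\ge1}\Big(\int_{X\otimes\C((t^{1/k}))}|\omega|\Big)T^k\in\cM[[T]].
\]
Here $\omega$ is a volume form, and $\cM$ is the Grothendieck ring of complex varieties with $\hat\mu$-action, localized at $\LL=[\A^1]$, as in \cite[\S2.2]{HN}. For a constant family, $Z_X=[X]\,T/(1-T)$. For singular $X$ we use the stringy zeta function of \ref{stringy}. We say that {\em the poles of a series lie in} $\mathcal P\subset\Q$ if the series belongs to
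\[
\cM\big[T,\ (1-\LL^iT^j)^{-1}:\ j>0,\ i/j\in\mathcal P\big].
\]

Our purpose is to extend (\ref{BB}) to these invariants. The orders of the coefficients at $t=0$ may be arbitrary. We only require the degeneration to be {\em regular} (\ref{regular}), which is the case for general leading coefficients. The orders select a toric orbifold $V$ with a line bundle $L$, a $\C^*$-action, and a function $F$ of weight one. Near a large complex structure limit, $V$ is a vector bundle and $X^*$ is the critical locus of $F$. In general, $(V,F)$ is one of the other phases of \cite{Wi,AGM}.

Let $h^{p,q}_\alpha(V,F)$ be the Hodge numbers of those twisted sectors whose group element acts on $L$ by $e^{2\pi i\alpha}$. The {\em charge} of a $\C^*$-fixed critical point of $F$ is the rational weight of $\C^*$ on the fibre of $L$. Precise definitions are given in \ref{charge} and \ref{hodge}.

\begin{theo}\label{main}
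Let $X$ be a regular degeneration of the $d$-dimensional Calabi--Yau complete intersections of a nef-partition, and let $(V,F)$ be its mirror. Then:

{\rm (i)} $h^{p,q}_\alpha(X)=h^{p,d-q}_\alpha(V,F)$ for all $p,q,\alpha$;

{\rm (ii)} the poles of $Z_X(T)$ lie in the set of charges of $(V,F)$;

{\rm (iii)} for every charge $s$, some $h^{p,q}_s(X)$ is nonzero.
\end{theo}

Summing (i) over $\alpha$ gives (\ref{BB}), and hence Batyrev's theorem. Parts (ii) and (iii) show that every pole $s$ gives a monodromy eigenvalue $e^{2\pi is}$. For smooth $X$ this is the Monodromy Property of \cite{HN}. Halle and Nicaise established it for abelian varieties, for degenerations with an equivariant Kulikov model, and for the largest pole. In the first two cases there is only one pole, whereas a regular degeneration can have several.

The duality applies to singularities as well.

\begin{theo}\label{local}
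Let $f\in\C[x_1,\dots,x_n]$ be a nonzero polynomial with $f(0)=0$, non-degenerate with respect to the compact faces of its Newton polyhedron. Then the poles of the local motivic zeta function $Z_{f,0}(T)$ lie in a finite set $\mathcal P$ with the following property. For $s\in\mathcal P$, the number $e^{2\pi is}$ is an eigenvalue of the Milnor monodromy of $f$ at points of $f^{-1}(0)$ arbitrarily close to $0$.
\end{theo}

This is the local motivic monodromy conjecture \cite{DL} for non-degenerate singularities. The study of this case began with Loeser \cite{Lo}, who assumed a non-resonance condition. Three variables were treated in \cite{LV,BV}, and the topological zeta function in four variables in \cite{ELT}. The closest result is that of Larson, Payne and Stapledon \cite{LPS}, who proved \ref{local} for simplicial Newton polyhedra and for $n=3$. A recent account is given in \cite{Es}.

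\begin{rem}
Part (i) of \ref{main} is a short deduction from a formula of Stapledon \cite{Sta}, along the lines of \cite{BM}. The main work is in (ii) and (iii). Several ideas used there have earlier sources. Removing candidate poles by a suitable choice of fan is the method of \cite{LPS,Qu}. For the positive orthant, \ref{witness} corresponds to the non-vanishing theorem for local $h$-polynomials in \cite{LPS}, which was proved by commutative algebra. Formula (\ref{eigen}) is a variant of the non-negative formulas for eigenvalues in \cite{Sta,LPS}. The comparison of vanishing cycles on two dual cones was proposed in \cite{GKR}.
\end{rem}

\begin{rem}
We do not claim that every charge is a pole. We prove nothing about orders of poles, Bernstein--Sato polynomials, or degenerations which are not regular.
\end{rem}

\subsection{Outline of paper}

Section 2 contains two tools. The first expresses a Milnor number on one toric variety through the decomposition theorem on the dual one. The second shows that a fixed critical point is detected by the cohomology of a specific twisted sector.

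In section 3 we construct the mirror of a degeneration and prove parts (i) and (iii) of \ref{main}.

Section 4 proves part (ii). If the terms of the zeta function belonging to a candidate pole do not cancel, then certain Milnor numbers on the mirror side are unbounded. This forces $F$ to have a critical point of the required charge.

In section 5 we apply these results to the positive orthant and prove \ref{local}.

\section{Functions on toric orbifolds}

\subsection{Triangulations and their multiplicities}

All cones are rational and strictly convex. Let $D$ be a cone in a lattice $\Lambda$, and let $U$ be the affine toric variety whose fan consists of the faces of $D$.

\begin{defi}
A {\em triangulation} $\Sigma$ of $D$ is a projective simplicial subdivision together with a nonzero lattice vector on each ray. These {\em generators} need not be primitive. We identify a cone of $\Sigma$ with its set of generators.

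A {\em box element} is a lattice point $\xi=\sum_{e\in\rho}\xi_ee$ with $\rho\in\Sigma$ and $0<\xi_e<1$. We put $\rho(\xi)=\rho$ and $|\xi|=\sum\xi_e$. The point $0$ is a box element.

If $\sigma$ is a cone subdivided by $\Sigma$, then $\Vol(\sigma)$ is the sum of the lattice determinants of the cones of $\Sigma$ of full dimension in $\sigma$. We put $\Vol(0)=1$.
\end{defi}

Let $\pi:V\to U$ be the corresponding toric morphism. Denote by $O_\rho$ and $V_\rho$ the orbit of $\rho\in\Sigma$ and its closure.

For a face $\tau\le D$, let $IC_\tau$ be the intersection complex of the closure of its orbit in $U$, placed so that it is $\Q$ in degree $0$ on the orbit. Its stalk along the orbit of $\sigma\ge\tau$ lives in even degrees. We denote its Poincar\'e polynomial by $g_{\tau\sigma}(z)$, where $z$ has degree $2$.

Dually, for a cone $\theta$ in $\Lambda$, put $U^\theta=\Spec\C[\theta\cap\Lambda]$ and let $IC^\theta$ be its intersection complex. The orbits of $U^\theta$ are tori $\T_\sigma$, $\sigma\le\theta$, of dimension $\dim\sigma$. The closed orbit is the origin $0$. Let $g^*_{\sigma\theta}(z)$ be the Poincar\'e polynomial of $IC^\theta$ along $\T_\sigma$. If $D$ has full dimension and $\tau^*\le D^\vee$ is the face dual to $\tau$, then $IC_\tau=IC^{\tau^*}$. The polynomials $g$ and $g^*$ are Stanley's $g$-polynomials, and by \cite[\S8]{St},
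\begin{equation}\label{inv}
\sum_{\tau\le\sigma\le\theta}(-1)^{\dim\sigma-\dim\tau}g_{\tau\sigma}\,g^*_{\sigma\theta}=
\begin{cases}1,&\tau=\theta,\\0,&\tau\ne\theta.\end{cases}
\end{equation}

By the toric decomposition theorem \cite{CMM}, $R\pi_*\Q_{V_\rho}$ is a direct sum of complexes $IC_\tau[-2j]$. Let $l_\tau(\rho;z)$ be the polynomial whose $j$-th coefficient is the multiplicity of this summand. Taking stalks gives
\begin{equation}\label{stalk}
\sum_{\tau\le\sigma}l_\tau(\rho;z)\,g_{\tau\sigma}(z)=h_\sigma(\rho;z).
\end{equation}
Here $h_\sigma(\rho;z)$ is the Poincar\'e polynomial of the fibre of $V_\rho$ over a point of the orbit of $\sigma$. For $z=uv$ it is the Hodge--Deligne polynomial of that fibre. It vanishes unless $\rho\subset\sigma$, and then it is the $h$-polynomial of the link of $\rho$ in $\Sigma|_\sigma$. In particular, $h_\sigma(\rho;1)$ counts the cones of full dimension in $\sigma$ which contain $\rho$, and $l_\tau(\rho;z)$ depends only on $\Sigma|_\tau$.

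\subsection{Critical points and Milnor numbers}

The affine open subset of $V$ attached to $\gamma\in\Sigma$ is a finite abelian quotient of $\A^\gamma\times\T'$, where $\T'$ is a torus. In this chart a monomial $x^m$ has order $\langle m,e\rangle$ along the coordinate hyperplane $y_e=0$. Critical points on $V$ and on $V_\rho$ are always taken in these charts.

Let $H$ be a function on $U$ with no exponent orthogonal to $\gamma$. For $e\in\gamma$, let $H_{\gamma,e}$ be the sum of the terms of $H$ whose exponents equal $1$ on $e$ and vanish on $\gamma\setminus\{e\}$. In the chart, $H_{\gamma,e}$ is $y_e$ times a function on $\T'$, and $\sum_eH_{\gamma,e}$ is the linear part of $H$. This gives the following.

\begin{lem}\label{crit}
Let $\rho\subset\gamma$. The orbit $O_\gamma$ contains a critical point of $H|_{V_\rho}$ if and only if the polynomials $H_{\gamma,e}$, $e\in\gamma\setminus\rho$, have a common zero in the torus. If some lattice point in the span of $\gamma$ has a non-integral $e$-coordinate, then $H_{\gamma,e}=0$.
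\end{lem}

Let $\cK$ be a constructible complex on an affine variety, embedded in an affine space. A function $H$ is called {\em $\cK$-singular} at a point $Q$ if $dH(Q)$ lies in the singular support of $\cK$. This does not depend on the embedding or on the extension of $H$. We use the following standard facts. For (a)--(c) see \cite[Chapters V and VIII]{KS}, and for (d) see \cite{Gi,Ma}.

\begin{itemize}
\item[(a)] The $\cK$-singular points form a closed algebraic set. A function is singular for a direct sum if and only if it is singular for a summand. Adding an element of $\mathfrak m_Q^2$ does not affect singularity at $Q$. If $\cK$ is constructible with respect to torus orbits, a singular point is critical for the restriction of $H$ to its orbit.

\item[(b)] If $H(Q)=0$ and $H$ is not $\cK$-singular at $Q$, then $(R\Gamma_{\{{\rm Re}\,H\ge0\}}\cK)_Q=0$.

\item[(c)] If $H$ is $R\pi_*\Q_{V_\rho}$-singular at $Q$, then $H|_{V_\rho}$ has a critical point over $Q$. This is the estimate for proper direct images. It holds for orbifolds because $\Q$ is locally a summand of the direct image from a chart.

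\item[(d)] Let $\cK$ be a shift of a perverse sheaf, and let $H$ have no singular point in a punctured neighbourhood of $Q$. Denote by $\mu_Q(H,\cK)$ the local intersection number of the graph of $dH$ with the effective characteristic cycle. Up to sign, it is the Euler characteristic of the vanishing cycles at $Q$.
\end{itemize}

Since the characteristic cycle is effective, $\mu_Q>0$ if $H$ is singular at $Q$. By conservation of number, $\mu_Q$ does not increase under small deformations of $H$.

\begin{defi}
Let $H$ be a function on $U^\theta$ with $H(0)=0$, and let $\Sigma$ be a triangulation of $\theta$. We call $H$ {\em adapted} to $\Sigma$ if the simplices ${\rm conv}(\rho)$, $\rho\in\Sigma$, triangulate the compact faces of the Newton polyhedron ${\rm conv}({\rm supp}\,H)+\theta$, and the restriction of $H$ to each compact face has no critical point in the torus.
\end{defi}

In the next statement, $\theta$ is a cone of characters on the left and the support of a fan on the right.

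\begin{prop}\label{milnor}
If $H$ is adapted to $\Sigma$, then
\[
\mu_0(H,IC^\theta)=\sum_\xi l_\theta(\rho(\xi);1),
\]
where $\xi$ runs over the box elements of $\Sigma$.
\end{prop}

\begin{proof}
By non-degeneracy, $H$ has no critical point near $0$ on any orbit $\T_\sigma$ with $\sigma\ne0$. The part of its Milnor fibre in $\T_\sigma$ has Euler characteristic $(-1)^{\dim\sigma-1}\Vol(\sigma)$, by \cite{Ko,MT}. Hence, by (d),
\[
\pm\mu_0=\sum_{\sigma\le\theta}(-1)^{\dim\sigma}\Vol(\sigma)\,g^*_{\sigma\theta}(1).
\]
The determinant of a cone $\rho$ is the number of box elements $\xi$ with $\rho(\xi)\subset\rho$. So $\Vol(\sigma)=\sum_\xi h_\sigma(\rho(\xi);1)$. Now apply (\ref{stalk}) and (\ref{inv}). Both sides of the statement are non-negative, which fixes the sign.
\end{proof}

\subsection{A non-vanishing theorem}

\begin{theo}\label{nonvan}
Let $D$ have full dimension, and let $\gamma\in\Sigma$ be a cone not contained in the boundary of $D$. Let $\kappa=\sum_{e\in\gamma}\kappa_ee$ be a lattice point, and let $H$ be a function on $U$ all of whose exponents $m$ satisfy $\langle m,\kappa\rangle=1$. Let $\rho\subset\gamma$ contain every $e$ with $\kappa_e\notin\Z$.

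If the $H_{\gamma,e}$, $e\in\gamma\setminus\rho$, have a common zero in the torus, then there is a face $\tau\le D$ such that $l_\tau(\rho;z)\ne0$ and $H$ is $IC_\tau$-singular at $0$.
\end{theo}

\begin{proof}
By \ref{crit}, there is a critical point $P\in O_\gamma$ of $H|_{V_\rho}$. It is fixed by the one-parameter subgroup $\kappa$. Put $\gamma_+=\{e\in\gamma\setminus\rho:\kappa_e>0\}$ and $Z^-=V_{\rho\cup\gamma_+}$. Let $Z^+$ be the closure of the set of points of $V_\rho$ which $\kappa$ attracts to $P$.

In the chart of any cone containing $\gamma$, the variety $Z^+$ is the image of $\A^{\gamma_+}\times\{{\rm pt}\}$. In particular, $Z^+\subset V_{\gamma\setminus\gamma_+}$. So $Z^+\cap Z^-$ lies in $V_\gamma$, which is covered by these charts. Therefore $Z^+$ and $Z^-$ have complementary dimensions in the rational homology manifold $V_\rho$, meet only at $P$, and have a positive intersection number there.

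Consider a non-constant monomial $x^m$ on $U$. If it is nonzero on $Z^-$, then $m\perp\rho\cup\gamma_+$, so $\langle m,\kappa\rangle\le0$. If it is nonzero on $Z^+$, then $m$ is orthogonal to $\gamma\setminus\gamma_+$ but not to $\gamma$, so $\langle m,\kappa\rangle>0$. Thus $\pi(Z^+)\cap\pi(Z^-)=\{0\}$, and $H$ vanishes on $Z^-$.

The numbers $\kappa_e$, $e\in\gamma_+$, are positive integers. So the terms of $H$ which survive on $Z^+$ are those of $\sum_{e\in\gamma_+}H_{\gamma,e}$. Since $P$ is critical, $H$ vanishes on $Z^+$ too.

Suppose that $H$ is not singular at $0$ for $\cK=R\pi_*\Q_{V_\rho}$. Replace $U$ by a small neighbourhood of $0$, and let $i:U_0\to U$ be the zero locus of $H$. The morphism $i^!\cK\to i^*\cK$ factors through $i^*R\Gamma_{\{{\rm Re}\,H\ge0\}}\cK$, so it is zero by (b). Take cohomology with supports in $\pi(Z^-)\subset U_0$, and put $Y=V_\rho\cap\pi^{-1}\pi(Z^-)$. By proper base change, the restriction map
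\[
H^*_Y(V_\rho)\longrightarrow H^*_Y(V_\rho\cap\pi^{-1}U_0)
\]
is zero. Hence the class of $Z^-$ restricts to zero in $H^*_{Y\cap Z^+}(Z^+)$. But $Y\cap Z^+\subset\pi^{-1}(0)$ is compact, and the integral of this class over $Z^+$ is the intersection number. This is a contradiction. By (a), $H$ is singular for some summand of $\cK$.
\end{proof}

\section{Mirrors of degenerating Calabi--Yau varieties}

\subsection{Charges}\label{setting}

Let $M,N$ be dual lattices of rank $\nu$, and let $\epsilon\in M$. Let $A\subset N$ be a finite set which spans $N_\R$ and satisfies $\langle\epsilon,a\rangle=1$ for all $a\in A$. Denote by $C^\vee$ the cone generated by $A$, and by $C\subset M_\R$ its dual. Let $F$ be a general linear combination of the monomials $x^a$, $a\in A$.

Let $\lambda$ be a convex, homogeneous, piecewise linear function on $C$. Its maximal domains of linearity and their faces form a fan $\cS$. Let $\Sigma$ be a triangulation of $C$ which refines $\cS$, and assume that $\lambda$ is integral on its generators. Then $F$ is a function on the toric orbifold $V$ of $\Sigma$. It has weight one under $\epsilon$, and $\lambda$ defines an equivariant line bundle $L$ on $V$.

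\begin{defi}\label{charge}
A cone $\gamma\in\Sigma$ is {\em critical} if $\epsilon=\sum_{e\in\gamma}\kappa_ee$ for some $\kappa_e\in\Q$, and $O_\gamma$ contains a critical point of $F$. Its {\em charge} is $\sum_{e\in\gamma}\kappa_e\lambda(e)$. We denote the finite set of charges by $\cR$.
\end{defi}

\begin{prop}\label{witness}
For every $s\in\cR$ there are a box element $\xi$ and a face $\tau\le C$ such that $\lambda(\xi)\equiv s\pmod\Z$, $l_\tau(\rho(\xi);z)\ne0$, and $F$ is $IC^{\tau^*}$-singular at $0$.
\end{prop}

\begin{proof}
Take a critical cone $\gamma$ of charge $s$. It is not contained in the boundary of $C$, because its span contains the interior point $\epsilon$. Put $\xi=\epsilon-\sum\lfloor\kappa_e\rfloor e$, and apply \ref{nonvan} with $\kappa=\epsilon$ and $\rho=\rho(\xi)$.
\end{proof}

\subsection{Regular degenerations}

Let $M_0,N_0$ be dual lattices of rank $n$. A {\em nef-partition} consists of lattice polyhedra $\Delta_1,\dots,\Delta_r$ in $(M_0)_\R$ which contain $0$ and whose Minkowski sum $\Delta$ is reflexive. Put $d=n-r$. Let $\mathbf P$ be a maximal projective crepant partial desingularization of $\mathbf P_\Delta$. Take Laurent polynomials $g_j$ over $\C(t)$ with Newton polyhedra $\Delta_j$, and let $X\subset\mathbf P$ be the intersection of the corresponding divisors. We use the residue $\omega$ of $d\log x/(g_1\cdots g_r)$ as the volume form.

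Put $M=M_0\oplus\Z e_1\oplus\dots\oplus\Z e_r$. Let $C$ be the cone generated by the polyhedra $\Delta_j+e_j$, and put $\epsilon=\sum e_j\in M$ and $\delta=\sum e_j^*\in N$. By \cite{BB1}, $C^\vee$ is the analogous cone of the dual nef-partition. In particular, it is generated by the set $A$ of its lattice points $a$ with $\langle\epsilon,a\rangle=1$. Write
\[
G=\sum_jx^{e_j}g_j=\sum_mc_m(t)\,x^m .
\]
Let $\lambda$ be the largest convex homogeneous function on $C$ with $\lambda(m)\le\ord_tc_m$ for all exponents $m$. Let $B$ be the set of exponents for which equality holds, and let $\bar c_b$ be the leading coefficient of $c_b$. For $\sigma\in\cS$ put
\begin{equation}\label{initial}
G_\sigma=\sum_{b\in B\cap\sigma}\bar c_b\,x^b .
\end{equation}

\begin{defi}\label{regular}
The degeneration $X$ is {\em regular} if no $G_\sigma$ with $\sigma\ne0$ has a critical point in the torus. A {\em mirror} of $X$ is the pair $(V,F)$ of \S\ref{setting}, for any triangulation $\Sigma$ refining $\cS$ with generators in $B$.
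\end{defi}

Taking initial forms shows that a regular $G$ is non-degenerate over $\C(t)$. So $X$ is transversal to the orbits of $\mathbf P$.

\subsection{The Hodge numbers}

For a variety $Z$ over $\C(t)$ put
\[
E(Z)=\sum(-1)^i\dim\big({\rm Gr}^p_{\mathcal F}{\rm Gr}^W_{p+q}H^i_c(Z_t)\big)_\alpha\,[\alpha]\,u^pv^q\in\Z[\Q/\Z][u,v].
\]
Here $W$ is Deligne's weight filtration for a nearby fibre, and $\mathcal F$ is the limit Hodge filtration. The index $\alpha$ denotes the generalized $e^{2\pi i\alpha}$-eigenspace of pull-back by the geometric monodromy. The invariant $E$ is additive and multiplicative \cite[\S2]{Sta}. For a function $h$ on $Z$, put $E(Z,h)=E(h^{-1}(0))-E(h^{-1}(1))$.

\begin{defi}\label{hodge}
The numbers $(-1)^{p+q}h^{p,q}_\alpha(X)$ and $(-1)^{p+q}h^{p,q}_\alpha(V,F)$ are the coefficients of $[\alpha]u^pv^q$ in
\[
E_X=\sum_\eta(uv)^{|\eta|}E(X\cap\mathbf P_{\rho(\eta)}),\qquad
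E_{V,F}=\sum_\xi[\lambda(\xi)](uv)^{|\xi|-r}E(V_{\rho(\xi)},F).
\]
The sums run over the box elements of the fan of $\mathbf P$ and of $\Sigma$, respectively.
\end{defi}

If $X$ is smooth, only $\eta=0$ contributes. In general, $\sum_\alpha h^{p,q}_\alpha(X)=h^{p,q}_{\rm st}(X)$.

For faces $\sigma$ of $C$, define $h^*_\sigma$ and $\ell_\sigma$ by
\[
h^*_\sigma(z)=(1-z)^{\dim\sigma}\sum_{m\in\sigma\cap M}[\lambda(m)]z^{\langle m,\delta\rangle}
=\sum_{\tau\le\sigma}\ell_\tau(z)\,g_{\tau\sigma}(z).
\]
Group the lattice points by their box elements and use (\ref{stalk}). This gives
\begin{equation}\label{box}
h^*_\sigma=\sum_\xi[\lambda(\xi)]z^{|\xi|}h_\sigma(\rho(\xi);z),\qquad
\ell_\tau=\sum_\xi[\lambda(\xi)]z^{|\xi|}l_\tau(\rho(\xi);z).
\end{equation}
Define $h^*_{\sigma^*}$ and $\ell_{\sigma^*}$ for the faces of $C^\vee$ in the same way, with $\epsilon$ in place of $\delta$ and $0$ in place of $\lambda$.

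For a nonzero face $\sigma\le C$, the restriction $G|_\sigma$ defines a hypersurface $H_\sigma$ in the torus $\T_\sigma/\C^*$ over $\C(t)$. We use the following specialization of Stapledon's theorem \cite[\S5]{Sta}. For a regular degeneration,
\[
uv\,E(H_\sigma)-(uv-1)^{\dim\sigma-1}
=(-1)^{\dim\sigma}\sum_{\tau\le\sigma}v^{\dim\tau}\ell_\tau(u/v)\,g_{\tau\sigma}(uv).
\]
The case of constant coefficients is in \cite{BM}. By homogeneity, the left side is $E(\T_\sigma,G|_\sigma)$, and in this form the formula also holds for $\sigma=0$.

\begin{proof}[Proof of \ref{main}{\rm (i)} and {\rm (iii)}]
Let $V'$ be the total space of the sum of the duals of the line bundles on $\mathbf P$ defined by $\Delta_1,\dots,\Delta_r$. Its fan is a triangulation of $C^\vee$ with generators in $A$. Its box elements $\eta$ correspond to those of the fan of $\mathbf P$, with the same $|\eta|$. Since $G$ is linear on the fibres,
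\[
E(V'_{\rho(\eta)},G)=(uv)^rE(X\cap\mathbf P_{\rho(\eta)}).
\]
Stratify $V'$ over the orbits $\T_\sigma$ of $U^C$. By (\ref{box}), Stapledon's formula and (\ref{inv}),
\begin{align}
(uv)^rE_X&=\sum_{\sigma\le C}h^*_{\sigma^*}(uv)\,E(\T_\sigma,G|_\sigma)\notag\\
&=\sum_{\tau\le C}(-v)^{\dim\tau}\ell_\tau(u/v)\,\ell_{\tau^*}(uv).\label{EX}
\end{align}
The same calculation on $V$ gives
\begin{equation}\label{EV}
(uv)^rE_{V,F}=\sum_{\tau\le C}(-v)^{\dim\tau^*}\ell_{\tau^*}(u/v)\,\ell_\tau(uv).
\end{equation}
As $\dim\tau+\dim\tau^*=d+2r$, we obtain $E_X(u,v)=(-v)^dE_{V,F}(u,v^{-1})$. This is (i).

By (\ref{box}), the polynomials $\ell$ have non-negative coefficients. The sign of a term of (\ref{EX}) is determined by the parity of its degree, so there is no cancellation. Let $s$ be a charge, and take $\xi,\tau$ from \ref{witness}. Then $[s]$ occurs in $\ell_\tau$. By \ref{milnor}, $\ell_{\tau^*}(1)=\mu_0(F,IC^{\tau^*})>0$. So $[s]$ occurs in $E_X$. This is (iii).
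\end{proof}

If we forget $\alpha$, then (\ref{EV}) becomes (\ref{EX}) for the dual nef-partition. Thus $\sum_\alpha h^{p,q}_\alpha(V,F)=h^{p,q}_{\rm st}(X^*)$, and (i) refines (\ref{BB}).

\section{Poles of zeta functions}

\subsection{Newton data}

Keep the notation of \S\ref{setting}. Put $\hat M=M\oplus\Z$ and $\hat N=N\oplus\Z$, and regard $M,N$ as sublattices. For $m\in C$ write $\hat m=(m,\lambda(m))$. Let $\hat C$ be the cone above the graph of $\lambda$. Its faces not containing $(0,1)$ are the lifts $\hat\sigma$ of the cones $\sigma\in\cS$. Denote by $k(w)$ the last coordinate of $w\in\hat N_\R$. If $w\in\hat C^\vee$ and $k(w)>0$, then $\hat C\cap w^\perp$ is the lift of a cone $\sigma(w)\in\cS$.

\begin{defi}\label{data}
{\em Newton data} consist of the objects of \S\ref{setting}, two disjoint finite sets $B,B_0\subset C\cap M$, nonzero numbers $\bar c_b$ for $b\in B\cup B_0$, and a vector $\delta\in\hat N$, such that:

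(i) $\lambda$ is integral on $B\cup B_0$, and the generators of $\Sigma$ lie in $B\cup B_0$;

(ii) for $\sigma\in\cS$, the function $\sum_{b\in(B\cup B_0)\cap\sigma}\bar c_bx^b$ is adapted to $\Sigma|_\sigma$;

(iii) $\langle\hat b,\delta\rangle=1$ for $b\in B$, while $\langle\hat b,\delta\rangle=0$ and $\hat b\in2\hat M$ for $b\in B_0$.
\end{defi}

A regular degeneration gives Newton data with $B_0=\emptyset$. The set $B_0$ is needed only in section 5. We define $G_\sigma$ by (\ref{initial}), and we put $\hat G=\sum_{b\in B}\bar c_bx^{\hat b}$.

Let $W$ be a variety with a $\hat\mu$-action and an invariant function $h$. We write $[W,h]$ for a fixed one of the two elements
\begin{equation}\label{two}
[h^{-1}(0)]-[h^{-1}(1)],\qquad[h^{-1}(0)]-\LL^{-1}[W]
\end{equation}
of $\cM$. Both are additive, and both vanish for a projection $\A^1\times W'\to\A^1$.

Let $\hat\mu$ act on $\T_\sigma$ by translation through the rational cocharacter $-\lambda|_\sigma$. The opposite convention changes everything by an automorphism of $\cM$ fixing $\LL$, so the choice does not affect poles. Put $\mathbf e_\sigma=[\T_\sigma,G_\sigma]$ if $\sigma\cap B_0=\emptyset$, and $\mathbf e_\sigma=0$ otherwise. The {\em zeta function} of the data is
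\begin{equation}\label{zeta}
\zeta(T)=\sum_{w\in\hat C^\vee\cap\hat N,\ k(w)>0}
(\LL-1)^{\nu-\dim\sigma(w)}\,\mathbf e_{\sigma(w)}\,\LL^{-\langle\epsilon,w\rangle}T^{k(w)}.
\end{equation}
Here the coefficient of each symbol $\mathbf e_\sigma T^k$ is summed first, in $\Z((\LL^{-1}))$. We will see in (\ref{regroup}) that it is a Laurent polynomial. So $\zeta\in\cM[[T]]$, and no completion of $\cM$ is needed.

\begin{theo}\label{poles}
For any Newton data, the poles of $\zeta$ lie in $\cR$.
\end{theo}

\subsection{Cancellation}

A {\em vertex} is the primitive generator $p$ of a ray of $\hat C^\vee$ with $k(p)>0$. The cones $\sigma(p)$ are the maximal cones of $\cS$. Put $s(p)=-\langle\epsilon,p\rangle/k(p)$. This is the value at $\epsilon$ of the linear extension of $\lambda|_{\sigma(p)}$. So {\em every critical cone contained in $\sigma(p)$ has charge $s(p)$}.

Let $\Xi$ be a triangulation of $\hat C^\vee$ whose generators are vertices and elements of $A$. For a cone $\beta\in\Xi$ containing a vertex, let $\sigma(\beta)$ be the value of $\sigma(w)$ on its relative interior. A lattice point in the relative interior of $\beta$ is {\em reduced} if its coefficients at all $a\in\beta\cap A$ are less than $1$.

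Every index in (\ref{zeta}) is uniquely of the form $w+\sum_{a\in S}n_aa$, where $w$ is a reduced point of some $\beta$, $S\subset A$, $\beta\cup S\in\Xi$, and the $n_a$ are positive integers. Each sum over $n_a$ gives a factor $(\LL-1)^{-1}$. Therefore
\begin{equation}\label{regroup}
\zeta=\sum_\beta\mathbf z_\beta\sum_{w\ {\rm reduced\ in}\ \beta}\LL^{-\langle\epsilon,w\rangle}T^{k(w)},
\end{equation}
where
\[
\mathbf z_\beta=\sum_{S\subset A,\ \beta\cup S\in\Xi}(\LL-1)^{\nu-|S|-\dim\sigma(\beta\cup S)}\,\mathbf e_{\sigma(\beta\cup S)}.
\]
The exponents are non-negative, because $\sigma(\beta\cup S)\perp S$. The poles of the inner sum in (\ref{regroup}) lie among the numbers $s(p)$, where $p$ runs over the vertices in $\beta$.

\begin{lem}\label{cancel}
Suppose that $\beta$ has a reduced point and $\mathbf z_\beta\ne0$. Then there is a cone $\gamma\supset\beta$ of $\Xi$, not contained in the boundary of $\hat C^\vee$, such that $\delta$ lies in the span of $\gamma$ and the polynomials $\hat G_{\gamma,a}$, $a\in\gamma\cap A$, have a common zero in the torus.
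\end{lem}

\begin{proof}
Let $w$ be a reduced point, and put $\sigma=\sigma(\beta)$. The sets $S\subset A$ with $\beta\cup S\in\Xi$ form a fan in $N_\R$. The function $G_\sigma$ is regular on its toric variety and restricts to $G_{\sigma(\beta\cup S)}$ on the orbit $O_S$. The group $\mu_{k(w)}$ acts through the $N$-component of $w$, and it preserves each term of $G_\sigma$. Call $S$ {\em allowed} if $\sigma(\beta\cup S)\cap B_0=\emptyset$. Then $\mathbf z_\beta$ is the sum of $[O_S,G_\sigma]$ over the allowed $S$.

Move a point of the relative interior of $\beta\cup S$ slightly in the direction $\delta$. By \ref{data}(iii) it stays in $\hat C^\vee$, and it enters the interior exactly when $S$ is allowed. Let $\gamma(S)\in\Xi$ be the cone whose relative interior it enters.

Fix a cone $\gamma$ which occurs for an allowed $S$. Write $\delta=\sum_{e\in\gamma}\delta_ee$, and put $\gamma_-=\{e:\delta_e\le0\}$. Then $\gamma(S)=\gamma$ if and only if $\gamma_-\subset\beta\cup S\subset\gamma$. So the union $W$ of these orbits is given in the chart of $\gamma\cap A$ by the equations $y_a=0$, $a\in\gamma_-\setminus\beta$. It suffices to show that $[W,G_\sigma]=0$ if the $\hat G_{\gamma,a}$ have no common zero.

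The exponents $b$ of $G_\sigma$ which survive on $W$ are those with $\hat b\perp\beta\cup\gamma_-$. They satisfy
\[
\sum_{e\in\gamma\setminus\gamma_-}\delta_e\langle\hat b,e\rangle=1 .
\]
Suppose that $\hat G_{\gamma,a}\ne0$. Then $\delta_a=1$, and $a\notin\beta$ by \ref{crit} applied to $w$. The displayed equation shows that the surviving terms which involve $y_a$ correspond exactly to the terms of $\hat G_{\gamma,a}$. Their sum is $y_a\varphi_a$, where $\varphi_a$ is a function on the torus factor of the chart.

By assumption, the $\varphi_a$ have no common zero. Order them, and partition $W$ according to the first $a$ with $\varphi_a\ne0$. On that piece, the substitutions $y_a\mapsto y_a+c/\varphi_a$, $c\in\C$, add $c$ to $G_\sigma$. They commute with every torus element preserving the terms of $G_\sigma$. So they descend from the chart and commute with $\mu_{k(w)}$. Thus $G_\sigma$ is equivariantly a projection to $\A^1$ on each piece, and $[W,G_\sigma]=0$.
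\end{proof}

\subsection{The choice of a triangulation}

\begin{proof}[Proof of \ref{poles}]
Call a vertex $p$ {\em good} if $s(p)\in\cR$, and {\em bad} otherwise. On $U^{\hat C^\vee}$ consider the functions
\[
F_\infty=F+\sum_{p\ {\rm good}}c_px^{2p},\qquad
F_j=F_\infty+\sum_{p\ {\rm bad}}c_px^{jp}\quad(j\ge2),
\]
with general coefficients. Each $F_j$ is adapted to some triangulation of $\hat C^\vee$ whose generators are among its exponents. Only finitely many fans can occur, so one fan $\Xi$ occurs for infinitely many $j$. We use this fan in (\ref{regroup}), and we consider only these $j$.

It suffices to show that $\mathbf z_\beta=0$ whenever $\beta$ has a reduced point and contains a bad vertex. Assume the contrary, and take $\gamma$ from \ref{cancel}.

\medskip
{\bf Step 1.} Let $\rho\subset\gamma$ consist of all the vertices in $\gamma$ and of those $a\in\gamma\cap A$ with $\delta_a\notin\Z$. Apply \ref{nonvan} to $\Xi$, $\hat G$ and $\kappa=\delta$. We obtain a face $\theta\le\hat C^\vee$ such that $l_\theta(\rho;z)\ne0$ and $\hat G$ is $IC^{\theta^*}$-singular at $0$. Since $\theta\supset\rho$ contains a vertex, $\theta^*=\hat\tau$ for some $\tau\in\cS$.

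\medskip
{\bf Step 2.} The terms $\bar c_bx^{\hat b}$, $b\in B_0$, lie in $\mathfrak m_0^2$. After we add them, $\hat G$ is still $IC^{\hat\tau}$-singular at $0$, and its restriction to $U^{\hat\tau}$ is adapted to the lift of $\Sigma|_\tau$. So its Milnor number is positive. By \ref{milnor}, the lifted triangulation has a box element $\hat\xi$ with
\begin{equation}\label{summand}
l_{\hat\tau}(\rho(\hat\xi);z)\ne0 .
\end{equation}

\medskip
{\bf Step 3.} Consider the lattice point $\delta-\sum_{a\in\gamma\setminus\rho}\delta_aa$. It lies in the span of $\rho$, and its coefficients at $\rho\cap A$ are not integers. Give $\Xi$ the generators $a$, $2p$ and $jp$ which come from $F_j$. By adding integral multiples of the elements of $\rho$, we obtain at least $j-1$ box elements with support $\rho$, because $\rho$ contains a bad vertex. Hence, by \ref{milnor},
\[
\mu_0(F_j,IC^\theta)\ge(j-1)\,l_\theta(\rho;1)\ge j-1 .
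\]
For fixed $j$, the coefficients at the bad vertices may be taken arbitrarily small. If $F_\infty$ had no $IC^\theta$-singular point in a punctured neighbourhood of $0$, then $\mu_0(F_\infty,IC^\theta)$ would bound all these numbers. Therefore $F_\infty$ has $IC^\theta$-singular points $Q\ne0$ arbitrarily close to $0$.

\medskip
{\bf Step 4.} Such a point $Q$ lies in $\T_{\theta'}$ for a nonzero face $\theta'\le\theta$, and it is critical for the restriction of $F_\infty$ to this orbit. There are only finitely many critical values, so we may assume that $F_\infty(Q)=0$. By Bertini's theorem, this is possible only if $\theta'$ contains no exponent of $F_\infty$. Thus $\theta'$ is generated by bad vertices, and its dual face is $\hat\sigma$ for some $\sigma\ge\tau$ in $\cS$. For good $p$ we have $x^{2p}\in\mathfrak m_Q^2$. So $F$ itself is $IC^\theta$-singular at $Q$.

\medskip
{\bf Step 5.} Let $\hat V$ be the toric variety of the lift of $\Sigma|_\sigma$ to $\hat\sigma$. By (\ref{summand}), a shift of $IC_{\hat\tau}=IC^\theta$ is a summand of the direct image of $\Q$ from $\hat V_{\rho(\hat\xi)}$. By (c), the restriction of $F$ to $\hat V_{\rho(\hat\xi)}$ has a critical point over $Q$. Its orbit corresponds to a cone $\gamma_1\in\Sigma$ whose relative interior lies in that of $\sigma$.

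No element of $A$ is orthogonal to $\gamma_1$, since $\theta'\cap A=\emptyset$. Both parts of \ref{crit} now show that all the $F_{\gamma_1,e}$, $e\in\gamma_1$, have a common zero. Hence $O_{\gamma_1}\subset V$ contains a critical point of $F$.

The critical locus of $F$ is closed and invariant under $\epsilon$. As $\epsilon\in C$, our critical point has a limit under this one-parameter subgroup. The limit is a fixed critical point, so it lies in the orbit of a critical cone $\gamma_2\supset\gamma_1$. Choose a vertex $p$ with $\gamma_2\subset\sigma(p)$. Then $s(p)$ is a charge, so $p$ is good. But $\sigma\subset\sigma(p)$, so $p\in\theta'$ and $p$ is bad. This contradiction proves the theorem.
\end{proof}

\subsection{The zeta function of a Calabi--Yau degeneration}

\begin{prop}\label{neron}
Let $X$ be a regular degeneration which is smooth over $\C(t)$. Then $Z_X=\LL^{-r}\zeta$, where $\zeta$ is formed with the first invariant in {\rm(\ref{two})}.
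\end{prop}

\begin{proof}
Fix $k$ and put $\varpi=t^{1/k}$. By \cite[\S2.2]{HN}, the coefficient of $T^k$ in $Z_X$ is computed on any $\mu_k$-equivariant weak N\'eron model over $\C[[\varpi]]$. It equals $\sum_i[Y_i]\LL^{-i}$, where $Y_i$ is the part of the special fibre along which $\omega$ has order $i$.

For $w\in N_0$ put
\[
h_j(w)=-\min_{m\in\Delta_j\cap M_0}\big(k\ord_tc_{m+e_j}+\langle m,w\rangle\big),\qquad h=\sum_jh_j .
\]
Let $g_{j,w}$ be the reduction of $\varpi^{h_j(w)}g_j(\varpi^wx)$. The lattice points of $\hat C^\vee$ at level $k$ are the $(w,l_1,\dots,l_r,k)$ with $l_j\ge h_j(w)$. At such a point, $G_\sigma$ is the sum of $x^{e_j}g_{j,w}$ over the $j$ with $l_j=h_j(w)$. So regularity implies that the $g_{j,w}$ define a smooth complete intersection $Z_w$ in the torus, possibly empty.

Choose an integer $c$ greater than all differences of the numbers $k\ord_tc_m$. Write $w=\sum n_aa$ in the generators of its cone in the fan of $\mathbf P$, and put $S=S(w)=\{a:n_a\ge c\}$. Call $w$ {\em basic} if all $n_a<c+1$. The finitely many sets $w+\Z_{\ge0}S(w)$, with $w$ basic, partition $N_0$.

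By the choice of $c$, the exponents of $g_{j,w}$ lie in the face of $\Delta_j$ on which all $a\in S$ are minimal. Hence $g_{j,w}$ does not change along $w+\Z_{\ge0}S$, and $Z_w$ is invariant under the subtorus generated by $S$. Let $Z'_w$ be the quotient. By reflexivity, $h$ increases by $1$ in each direction $a\in S$. The function $\sum y_jg_{j,w}$ is linear in $y\in\A^r$. So the sum in (\ref{zeta}) over $w+\Z_{\ge0}S$ and over all $l_j$ equals
\begin{equation}\label{piece}
\LL^{r-h(w)}\,[Z'_w\times\A^S]\,T^k .
\end{equation}

If $Z'_w\ne\emptyset$, then $X$ meets the orbit of $S$, by Hensel's lemma. As $X$ is smooth and transversal to the orbits, $S$ is then unimodular. The polyhedra $w+\R_{\ge0}S(w)$ for these basic $w$ are disjoint. Together with the fan of $\mathbf P$, they define a separated toric scheme over $\C[[\varpi]]$ with an action of $\mu_k$.

The closure of $X$ in this scheme is smooth. In the chart of $w$ its special fibre is $Z'_w\times\A^S$, and $\omega$ has order $h(w)$ there. Every $\C((\varpi))$-point of $X$ extends to one of these charts. To find the chart for a point of the toric boundary, replace its zero coordinates by high powers of $\varpi$. So the closure is an equivariant weak N\'eron model, and (\ref{piece}) gives the statement.
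\end{proof}

\begin{defi}\label{stringy}
If $X$ is singular, we put $Z_X=\LL^{-r}\zeta$. The coefficient of $T^k$ is still the sum of the series $\sum_{w\in N_0}[Z_w]\LL^{-h(w)}$, that is, the integral of $|\omega|$ over the part of $X$ in the torus.
\end{defi}

Part (ii) of \ref{main} now follows from \ref{poles} and \ref{neron}. Together with (iii), it gives the following.

\begin{coro}
Every regular degeneration of smooth Batyrev--Borisov Calabi--Yau varieties has the Monodromy Property.
\end{coro}

\begin{exam}
Consider the quartic surfaces
\[
x_0^2(x_1^2+x_2^2+x_3^2)+x_1^4+x_2^4+x_3^4+t\,x_0^4=0 .
\]
The fan $\cS$ has two maximal cones. One is generated by the exponents $b_0$ of $x_0^4$ and $b_i$ of $x_0^2x_i^2$. In its chart, $F$ has no linear term. Since $\epsilon=\frac12(b_1+b_2+b_3-b_0)$, this cone is critical of charge $-\frac12$. The box element $\frac12\sum b_i$ contributes $1$ to $h^{1,1}_{1/2}$, which is the vanishing cycle of the node. The poles lie in $\{0,-\frac12\}$. Compare the quartic with two poles in \cite{HN}.
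\end{exam}

\section{The duality in singularity theory}

\subsection{The mirror of a non-degenerate singularity}

Let $f$ be as in \ref{local}. Take $M=\Z^n$ with basis $e_1,\dots,e_n$. Let $A$ be the dual basis, and put $\epsilon=\sum e_i$. Then $C$ is the positive orthant, and $F$ is a linear function on $\C^n$.

Let $B$ be the set of exponents of $f$ on the compact faces of its Newton polyhedron, and let $\bar c_b$ be their coefficients. Define $\lambda$ by requiring that $\hat C$ be generated by $(0,1)$, the vectors $(e_i,0)$, and the vectors $(b,-1)$, $b\in B$. Fix a large even number $K$. Let $B_0$ consist of the points $Ke_i$ for which the $i$-th axis does not meet the Newton polyhedron. Let $g=\sum_{b\in B_0}\bar c_bx^b$ have general coefficients.

The fan $\cS$ is the coherent subdivision given by the heights $-1$ on $B$ and $0$ on the $e_i$ with $Ke_i\in B_0$. The fan over the Newton boundary of $f+g$ is obtained by changing the latter heights to $-1/K$. For large $K$ it therefore refines $\cS$, and $B$ stays on the Newton boundary. By Bertini's theorem, $f+g$ is non-degenerate. Let $\Sigma$ be a projective triangulation of its Newton boundary with vertices in $B\cup B_0$. With $\delta=(0,-1)$, we obtain Newton data.

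Recall that $Z_{f,0}=\sum_{k\ge1}Z_kT^k$. Here $\LL^{nk}Z_k$ is the class of the variety of $k$-jets $\phi$ at the origin with $f(\phi)\equiv t^k\bmod t^{k+1}$, on which $\mu_k$ acts by rescaling $t$. The next statement is a form of the formula of \cite{Gu,BN}.

\begin{prop}\label{jets}
Let $\zeta$ and $\zeta'$ be the zeta functions {\rm(\ref{zeta})} for the first and the second invariant in {\rm(\ref{two})}. Then
\[
Z_{f,0}=\frac{\zeta'+\LL^{-1}T}{1-\LL^{-1}T}-\zeta .
\]
In particular, the poles of $Z_{f,0}$ lie in $\cR\cup\{-1\}$.
\end{prop}

\begin{proof}
Let $J_k$ be the variety of $k$-jets at the origin with $f(\phi)\equiv0\bmod t^k$. Let $h$ be the coefficient of $t^k$ in $f(\phi)$, and put $N_k=\LL^{-nk}[h^{-1}(0)]$ and $N_0=1$. The actions on $J_k$ and on $h^{-1}(0)$ extend to $\C^*$, so they do not affect the classes in $\cM$. The two values of $\LL^{-nk}[J_k,h]$ are thus $N_k-Z_k$ and $N_k-\LL^{-1}N_{k-1}$. It remains to identify them with the coefficients of $T^k$ in $\zeta$ and $\zeta'$.

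Stratify $J_k$ by the vector $w$ of the orders of the components of $\phi$, with $w_i=k+1$ if $\phi_i=0$. Let $d(w)=\min_{b\in B}\langle b,w\rangle$, and let $f_w$ be the initial form of $f$.

Suppose that $d(w)<k$. Then $f_w$ vanishes at the leading coefficients of $\phi$, so some $\partial f_w/\partial x_i$ does not. Partition the stratum by the first such $i$. The coefficient of $t^{w_i+k-d(w)}$ in $\phi_i$ does not occur in the equations of $J_k$. It enters $h$ linearly, with an invertible factor. So the stratum contributes $0$.

Suppose that $d(w)\ge k$. Then $h$ is $G_{\sigma(w,k)}$, evaluated at the leading coefficients. The stratum contributes the term of (\ref{zeta}) with index $(w,k)$. If $w_i=k+1$, this term is to be summed over all $w_i>k$, since $(\LL-1)\sum_{j>k}\LL^{-j}=\LL^{-k}$. Finally, $\sigma(w,k)$ misses $B_0$ exactly when all $w_i$ are positive. So all terms of (\ref{zeta}) are accounted for. The last assertion follows from \ref{poles}.
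\end{proof}

\subsection{Eigenvalues of the monodromy}

Let $s\in\Q\setminus\Z$. For $Q\in f^{-1}(0)$, let $\chi_s(Q)$ be the alternating sum of the multiplicities of $e^{2\pi is}$ on the cohomology of the Milnor fibre at $Q$. Extend this constructible function by zero. Let $\Phi$ be the Milnor fibre of $g$ at $0$; it is empty if $B_0=\emptyset$.

\begin{prop}\label{eig}
With integration against the Euler characteristic,
\begin{equation}\label{eigen}
\chi_s(0)-\int_\Phi\chi_s\,d\chi=(-1)^{n-1}\sum_{\lambda(\xi)\equiv s}l_C(\rho(\xi);1),
\end{equation}
where $\xi$ runs over the box elements of $\Sigma$.
\end{prop}

\begin{proof}
For $B_0=\emptyset$ this is Varchenko's formula \cite{Va} in the form of \cite{Sta}. In general, write $\chi_s=\sum_I\chi_s^I$, where $\chi^I_s$ comes from the part of the Milnor fibre in the coordinate torus $(\C^*)^I$. We claim that the left side of (\ref{eigen}), formed with $\chi_s^I$, equals
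\[
(-1)^{|I|-1}\sum_{\lambda(\xi)\equiv s}h_{C\cap\R^I}(\rho(\xi);1).
\]
This implies (\ref{eigen}) by (\ref{stalk}) and M\"obius inversion, since all $g_{\tau\sigma}$ equal $1$ for the orthant. If $f$ vanishes on $\C^I$, both expressions in the claim are zero. Otherwise we restrict to $\C^I$, and so assume that $|I|=n$.

Take a smooth toric modification of $\C^n$ whose fan refines the normal fans of the Newton polyhedra of $f$ and $g$. Since $g$ is general, the toric divisors and the two strict transforms have normal crossings near the fibre over $0$. For a primitive generator $w$ of a ray, let $E_w$ be its orbit minus the strict transform of $f^{-1}(0)$. By A'Campo's formula \cite{AC}, $\chi^I_s$ is the sum of the direct images of the characteristic functions of those $E_w$ for which $d(w)>0$ and $s\,d(w)\in\Z$.

Fix such a $w$, and put $\sigma=\sigma(w,d(w))$. We show that the contribution of $w$ is $(-1)^{n-1}\Vol(\sigma)/d(w)$ if $\dim\sigma=n$, and is $0$ otherwise. This proves the claim. Indeed, each maximal cone of $\cS$ comes from exactly one ray $w$, and $\lambda=-w/d(w)$ on it. Moreover, the box elements in a maximal simplex of this cone are equally distributed among the values $\lambda(\xi)\in d(w)^{-1}\Z/\Z$.

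If all $w_i>0$, then $E_w$ maps to $0$. Its contribution is $\chi(E_w)=\chi(\{f_w=1\})/d(w)$, where level sets are taken in $(\C^*)^n$. Kouchnirenko's formula \cite{Ko} gives the required value.

Suppose that some $w_i=0$. Then $E_w$ misses the fibre over $0$, and $g$ is not identically zero on $E_w$. Let $w'$ run over the generators adjacent to $w$ for which $w+w'$ has positive coordinates. Let $f',g'$ be the initial forms of $f,g$ for $w+w'$, and let $d'>0$ be the order of $g$ along the divisor of $w'$. Let $E'$ be the orbit of the cone $(w,w')$ minus both strict transforms.

A'Campo's formula for $g$ on the divisor of $w$ shows that the contribution of $w$ is $-\sum_{w'}d'\chi(E')$. The variety $\{f'=g'=1\}$ covers $E'$ with degree $d(w)d'$. The two-dimensional torus generated by $w,w'$ rescales $f'$ and $g'$ independently. Hence the fibres of $(f',g')$ over $(\C^*)^2$ are isomorphic, and those over $(1,0)$ and $(0,1)$ have Euler characteristic zero. Therefore
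\[
-d(w)\,d'\chi(E')=-\chi(\{f'=g'=1\})=\chi(\{f'+g'=1\}).
\]

For suitable $c$, the functional $w'+cw$ exhibits $f'+g'$ as the restriction of $f+g$ to a face of its Newton boundary contained in $\sigma$. Conversely, consider a facet of this boundary contained in $\sigma$. Its normal has positive coordinates, so it is not proportional to $w$. Hence the facet contains points of both $B$ and $B_0$. It arises from exactly one $w'$, namely the one in the plane spanned by $w$ and the normal. Kouchnirenko's formula again gives the required value.
\end{proof}

\begin{proof}[Proof of \ref{local}]
By \ref{jets}, the poles lie in $\mathcal P=\cR\cup\{-1\}$. If $s\in\mathcal P$ is an integer, then $e^{2\pi is}=1$ is an eigenvalue on $H^0$ of the Milnor fibre.

Let $s\in\cR\setminus\Z$, and take $\xi$ and $\tau$ from \ref{witness}. The linear function $F$ has no critical point on a coordinate subspace of positive dimension. So $\tau^*=0$, that is, $\tau=C$. Hence the right side of (\ref{eigen}) is nonzero, and $\chi_s$ does not vanish identically in any neighbourhood of the origin.
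\end{proof}

\end{document}
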